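\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\cC}{\mathcal C}
\newcommand{\CE}{\mathcal C^{n+1}_{\mathcal E}}
\newcommand{\iv}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sE}{\mathsf E}
\newcommand{\sB}{\mathsf B}
\newcommand{\sS}{\mathsf S}
\newcommand{\sU}{\mathsf U}
\newcommand{\sD}{\mathsf D}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The cone of flag vectors of Eulerian posets\\ has tower-type complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The numbers of extreme rays and of facets of the closed cone of flag vectors
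of Eulerian posets are shown to grow like a tower of twos whose height is
linear in the rank. Deciding whether a given linear inequality holds for the
flag vectors of all Eulerian posets is shown to be {\sc Tower}-complete.
In particular, no algorithm decides it in elementary time.
\end{abstract}

\section{Introduction}

A graded poset is Eulerian if each of its nontrivial intervals has as many
elements of even rank as of odd rank. The linear equations on the flag vectors
of these posets were found by Bayer and Billera \cite{BB}. For two neighbouring
classes the linear inequalities are known as well. The closed cone of flag
vectors of all graded posets has a Catalan number of extreme rays, one for each
antichain of intervals of ranks (Billera and Hetyei \cite{BiH}). For
Gorenstein$^*$ posets the cone is simplicial (Stanley \cite{St}, Karu \cite{Ka}).

Let $\CE$ be the closed cone of flag vectors of Eulerian posets of rank $n+1$.
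Bayer and Hetyei \cite{BH1} determined it through rank seven, where it has 24
extreme rays and 23 facets. In every rank they found
$\binom{n}{\lfloor n/2\rfloor}$ extreme rays and a family of facets. Their
Conjecture~3.3 would make $\CE$, up to rescaling, a linear section of the
Billera--Hetyei cone, with at most doubly exponentially many faces. Later work
gave a further facet in rank eight \cite{BH2} and the possible signs of the
$cd$-coefficients \cite{Ba1}. See \cite{Ba2} for a survey, and \cite{Ne} for
complexity questions about polytopes and spheres.

We determine the order of complexity of $\CE$. Put $T_0=1$ and
$T_{k+1}=2^{T_k}$. Theorem~\ref{main1} says that, for an absolute constant
$\kappa>0$, the numbers of extreme rays and of facets both lie between
\[ T_{\lfloor \kappa n\rfloor}\quad\mbox{and}\quad T_{n+5}. \]
A cone with many faces might still admit an easy test for valid inequalities.
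Theorem~\ref{main2} says that this one does not: the problem is
{\sc Tower}-complete. For graded posets, by contrast, the criterion of
\cite{BiH} takes time polynomial in the length of the list of coefficients.

Section~\ref{s-diag} replaces posets by weighted graphs, called diagrams, and
gives the upper bounds. Section~\ref{s-net} shows that faces of the cone can
simulate local inequalities between weighted numbers of paths in a labelled
graph. Section~\ref{s-count} uses a fixed list of such inequalities to force a
counter of length $T_k$. The idea of indexing the digits of one counter by the
values of the previous one is Stockmeyer's \cite{Sto}.
Section~\ref{s-main} contains the two theorems.

\subsection{Background}

We use the terminology of \cite{BH1}. For a graded poset $P$ of rank $n+1$ and
$S\subseteq[1,n]$, the number of chains with rank set $S$ is $f_S(P)$. The
poset is \emph{half-Eulerian} if its horizontal double, which has flag numbers
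$2^{|S|}f_S(P)$, is Eulerian. We quote three facts.
\begin{enumerate}
\item[(F1)] An Eulerian poset of even rank $d\ge2$ satisfies
$\sum_{S\subseteq[1,d-1]}(-1/2)^{|S|}f_S=0$ \cite[Corollary 1.3]{BH1}.
\item[(F2)] A graded poset is half-Eulerian if and only if its M\"obius function
vanishes on all intervals of positive even rank \cite[Section 5]{BH2}.
\item[(F3)] For each even $d\ge4$ there is a graded poset of rank $d$ with
M\"obius function $-4$ whose proper intervals are all half-Eulerian. It is
$P(d-1,\{[1,2],[2,d-1]\},3)$; see \cite[Propositions 2.4 and 2.6]{BH1} and the
proof of the latter.
\end{enumerate}
It is convenient to rescale. From now on $\cC$ is the closed cone generated by
the vectors $(2^{-|S|}f_S(P))_S$, for $P$ Eulerian of rank $n+1$.

\subsection{Windows}

A \emph{window} is an open real interval $(u,v)$ with integer ends
$0\le u<v\le n+1$. It \emph{crosses} the ranks $u+1,\dots,v-1$. An
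\emph{interval system} $\iv$ is an antichain of windows of length at least two.
The left ends of its members are its \emph{starts}. A window is \emph{free} if
it contains no member of $\iv$.

Let $\chi_\iv$ be the vector whose $S$-coordinate is $1$ if $S$ cuts $(0,n+1)$
into free windows, and $0$ otherwise. These are the extreme vectors of
\cite{BiH}. Put
\[ \mu_\iv(s,t)=\sum_j(-1)^j\,
 \#\{\mbox{ways to cut $(s,t)$ into $j$ free windows}\}. \]
Let $\phi(u)=\phi_\iv(u)$ be the least $v$ for which $(u,v)$ is not free, or
$\infty$ if there is none. The \emph{orbit} of $u$ is
$\mathrm{Orb}(u)=\{u,\phi(u),\phi^2(u),\dots\}$. Below, a statement in square
brackets stands for $1$ if true and $0$ if false. The first part of the next
lemma is a form of Anick's description of chains in a monomial algebra
\cite{An}.

\begin{lemma}\label{orbit}
We have $\mu_\iv(s,t)=[t\in \mathrm{Orb}(s)]-[t\in \mathrm{Orb}(s+1)]$.
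If some rank in $(s,t)$ is crossed by no member contained in $(s,t)$, then
$\mu_\iv(s,t)=0$.
\end{lemma}
\begin{proof}
By the geometric series, $\mu_\iv$ gives the entries above the diagonal of the
inverse of the matrix $([u\le v<\phi(u)])_{u,v}$. The rows of this matrix indexed
by $\mathrm{Orb}(s)$ add up to the indicator of $[s,n+1]$. Subtracting the same
identity for $s+1$ proves the formula. For the second claim, inserting or
deleting the cut at the given rank is a sign-reversing involution.
\end{proof}

\section{Diagrams}\label{s-diag}

A \emph{layered graph} is a finite directed multigraph whose vertices lie in
layers $0,1,2,\dots$, with each edge going from one layer to the next and
carrying a positive weight. The weight $\wt(p)$ of a path is the product of its
edge weights. A path is \emph{full} if it joins the first layer to the last.

\begin{definition}
A \emph{diagram} $Q$ is a layered graph with layers $0,\dots,n+1$, together with
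a family of \emph{free} paths that is closed under taking subpaths and contains
all paths of length at most two. For a full path $p$, let $\iv_p$ consist of the
minimal windows over which $p$ is not free. The \emph{flag vector} of $Q$ is
\[ f(Q)=\sum_{p\ \mathrm{full}}\wt(p)\,\chi_{\iv_p}. \]
For any path $p$, let $\mu(p)$ be the sum of $(-1)^j$ over its factorizations
into $j$ free paths of positive length. The diagram is \emph{balanced} if
$\sum_{p:x\to y}\wt(p)\mu(p)=0$ whenever $y$ lies a positive even number of
layers after $x$.
\end{definition}

The next lemma uses the first-atom rule of \cite{BiH}, in the form given in
\cite{BH2}.

\begin{lemma}\label{todiag}
If $P$ is Eulerian, then some balanced diagram has flag vector
$(2^{-|S|-1}f_S(P))_S$.
\end{lemma}
\begin{proof}
Give each edge of the Hasse diagram weight $1/2$, and order each rank linearly.
Call a saturated chain $p_u<\dots<p_v$ free if, for $u<i<v$, the element $p_i$ is
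one of the first two atoms of $[p_{i-1},p_v]$. This property passes to subpaths.
It holds in length two because an Eulerian interval of rank two has two atoms.
An interval of rank $d$ has $2^{d-1}$ free maximal chains, of total weight $1/2$.
This gives the flag vector. It also gives
$\sum_{p:x\to y}\wt(p)\mu(p)=\sum_S(-1/2)^{|S|+1}f_S([x,y])$, which vanishes in
even rank by (F1).
\end{proof}

\begin{lemma}\label{finite}
There is a list of at most $T_{n+4}$ balanced diagrams, each with integer weights
and one vertex in layer $0$, such that the flag vector of every balanced diagram
is a nonnegative combination of theirs.
\end{lemma}
\begin{proof}
We build one diagram $W$ from the top down, starting with a single vertex in
layer $n+1$. Suppose the layers after $i$ are built. An \emph{arrow} is a pair
$(y,\Phi)$, where $y$ is in layer $i+1$ and $\Phi$ is a set of free paths from
$y$ that is closed under initial segments and contains those of length at most
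one. An arrow specifies a possible new edge $e$ into $y$, with $ep$ free exactly
when $p\in\Phi$. A possible new vertex is a nonnegative weight vector on the
arrows. The balance equations between it and the later vertices define a
rational polyhedral cone $K_i$ of such vectors. Layer $i$ of $W$ consists of one
primitive integer vector on each extreme ray of $K_i$. The list consists of the
parts of $W$ reachable from its vertices in layer $0$.

Let $Q$ be balanced. Merging its last layer into one vertex preserves balance
and the flag vector. Suppose that $Q$ agrees with $W$ after layer $i$, so that
each edge leaving layer $i$ determines an arrow. We make two changes.

First, suppose edges $e,e'$ from the same vertex $x$ determine the same arrow.
Merge them into one edge $\bar e$, adding the weights. Split each edge $d$ into
$x$ into two edges $d_e,d_{e'}$, dividing its weight in the ratio
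$\wt(e):\wt(e')$. To decide whether a path through $d_e$ is free, read $d_e$ as
$d$ and $\bar e$ as $e$; do likewise for $d_{e'}$. For paths starting with
$\bar e$ the two readings agree. Between any two vertices, the total weight of
paths with a given pattern of free subpaths is unchanged. Repeat until no such
pair remains.

Second, each vertex $x$ of layer $i$ is now a vector $\sum_j c_j(x)x_j\in K_i$,
where $c_j(x)\ge0$ and the $x_j$ form layer $i$ of $W$. Replace layer $i$ by the
$x_j$. Replace each edge $d$ into $x$ by edges $d_j$ into $x_j$, of weight
$c_j(x)\wt(d)$, for all $j$ with $c_j(x)>0$. Decide freeness by reading $d_j$ as
$d$. Sums over paths passing through layer $i$ are unchanged. A balance sum
ending at $x_j$ is a combination of old ones, and one starting at $x_j$ vanishes
by definition. So we may proceed to layer $i-1$. At $i=0$ the same decomposition
expresses $f(Q)$ in the required form.

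It remains to count. Let $s$ be the number of paths of $W$, including trivial
ones, in the layers after $i$. There are at most $s2^s\le4^s$ arrows and at most
$s$ equations. An extreme ray of $K_i$ is determined by its support, which has
at most $s+1$ elements. So the next value $s'$ satisfies
$s'\le(s+1)^24^{s(s+1)}\le2^{6s^2}$, whence $16s'^2\le2^{16s^2}$. Initially
$16s^2=T_3$, and there are $n+1$ steps.
\end{proof}

In the next proof we create symmetry by using all labellings of a structure at
once. This is in the spirit of constructions that extend partial automorphisms
\cite{HL}. Cancelling M\"obius values by gluing goes back to
\cite[Appendix A]{BH1}.

\begin{lemma}\label{realize}
For each diagram $Q$ in the list, $f(Q)$ lies in the closed cone of flag vectors
of half-Eulerian posets.
\end{lemma}
\begin{proof}
Using parallel edges, assume all weights are $1$. Fix $N\ge2$.

\emph{Step 1.} For each vertex $q$ we construct a layered graph $G_q$, all of it
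reachable from a root, and a graph map $\pi:G_q\to Q$ sending the root to $q$,
with these properties.
\begin{enumerate}
\item[(i)] The part of $G_q$ reachable from $x$ is isomorphic to $G_{\pi x}$,
compatibly with $\pi$.
\item[(ii)] Each edge leaving $\pi x$ has $M_i$ lifts leaving $x$, where $M_i$
depends only on the layer $i$ of $x$.
\item[(iii)] If $y$ is reachable from $x$, one of two cases holds. Either there is
one path from $x$ to $y$, and its image is free. Or there are at least $N$ paths,
none has a free image, and all nonfree paths from $\pi x$ to $\pi y$ occur
equally often as images.
\end{enumerate}
In the last layer $G_q$ is a point. For $q$ in layer $i$, let $H$ consist of a
root and, for each edge $q\to q'$, an edge to the root of a new copy of $G_{q'}$.
Call a vertex of $H$ \emph{heavy} if no path to it from the root has a free
image. By (iii), every other vertex is reached by just one path. Hence the
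successors of a heavy vertex are heavy. The successors of the root are not heavy.

Regard the vertices of $H$ as elements of $[1,t]$, with the same $t$ for all $q$
in layer $i$. For each permutation $\sigma$ of $[1,t]$ take $N$ copies of $H$,
in which vertex $y$ is labelled $\sigma(y)$. Identify all the roots. Identify
two heavy vertices whenever the parts reachable from them are equal as labelled
graphs with maps to $Q$, and identify the corresponding edges. This is $G_q$.

Each copy of $H$ embeds in $G_q$, and no vertex but the root acquires new
outgoing edges. This gives (i), and (ii) with $M_i=Nt!$. It also gives (iii),
except when $x$ is the root and $y$ is heavy. In that case a path from $x$ to $y$
stays in the copy containing its first edge. By (i), every heavy vertex of $H$
over $\pi y$ becomes $y$ in the same number of copies, and this number is at
least $N$. By (ii), all nonfree paths from $q$ to $\pi y$ have equally many lifts
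from the root of $H$. These lifts are exactly the paths from the root to heavy
vertices over $\pi y$. So (iii) holds.

\emph{Step 2.} Take $q$ in layer $0$, and order $G_q$ by reachability. Its
maximal intervals are graded posets $P_1,P_2,\dots$ of rank $n+1$. Let $c(x,y)$
count the paths from $x$ to $y$. For each such path $p$, (iii) gives
$1/c(x,y)=[\pi p\mbox{ is free}]+O(1/N)$. Implied constants in this proof depend
only on $Q$. We can count chains with a given rank set by summing, over maximal
chains, the product of $1/c$ over the gaps. With $M=\prod M_i$, this and Hall's
formula for the M\"obius function give
\[ \frac1M\sum_j f(P_j)=f(Q)+O(1/N),\qquad
 \mu(x,y)=\sum_{p:x\to y}\mu(\pi p)+O(c(x,y)/N). \]
Let $[x,y]$ have positive even rank. In the first case of (iii), which includes
rank two, it is a chain and $\mu(x,y)=0$. In the second case the sum over $p$
vanishes, because $Q$ is balanced and free paths contribute zero. So
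$\mu(x,y)=O(c(x,y)/N)$.

\emph{Step 3.} Glue a graded poset $A$ of the same rank as $[x,y]$ into $P_j$ by
identifying its bottom and top with $x$ and $y$. By Hall's formula this adds
$\mu(A)+1$ to $\mu(x,y)$. Other old values are unchanged, since the new chains
cancel in pairs on inserting or deleting $x$ or $y$. A new interval not contained
in $A$ has M\"obius function zero, since $x$ or $y$ is an interior element
comparable to all the others.

A chain thus adds $1$, and the poset of (F3) adds $-3$. So $O(|\mu(x,y)|)$
gluings make $\mu(x,y)$ zero. Do this for all the original intervals of positive
even rank. By (F2) the result is half-Eulerian. Between $x$ and $y$ we have glued
in only $O(c(x,y)/N)$ paths. Hence the new maximal chains number $O(1/N)$ times
the old ones, and $\frac1M\sum_j f(P_j)$ changes by $O(1/N)$. Let $N\to\infty$.
\end{proof}

\begin{proposition}\label{cone}
The cone $\cC$ is the set of flag vectors of balanced diagrams. It has at most
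$T_{n+4}$ generators, computable in time elementary in $T_{n+4}$.
\end{proposition}
\begin{proof}
This set is a convex cone, by disjoint union and scaling. It is finitely
generated, hence closed, by Lemma~\ref{finite}, whose construction is effective.
It contains $\cC$ by Lemma~\ref{todiag}. By Lemma~\ref{realize} it lies in the
half-Eulerian cone, which lies in $\cC$ by horizontal doubling.
\end{proof}

The proof identifies $\cC$ with the half-Eulerian cone, so our theorems apply to
half-Eulerian posets too.

\section{Networks}\label{s-net}

Let $\Sigma$ be a finite alphabet. A \emph{rule} is a pair of functions
$\alpha,\beta:\Sigma\to\mathbb Z$. It gives the two-letter word $ab$ the
\emph{sign}
\[ [\alpha(a)+\beta(b)=1]-[\alpha(a)+\beta(b)=0]. \]

\begin{definition}
A \emph{program} of length $m$ consists of a language $\cL\subseteq\Sigma^m$ and
$q$ rules, each imposed at some of the positions $j\in[1,m-1]$. A \emph{network}
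is a layered graph with layers $0,\dots,m$ and edges labelled by $\Sigma$.

For a rule imposed at $j$ and vertices $x,y$ in layers $j-1,j+1$, the
\emph{excess} is the weight of the negative paths from $x$ to $y$ minus the weight
of the positive ones, or $0$ if that difference is negative. Multiply each excess
by the total weight of the paths from layer $0$ to $x$, and by that of the paths
from $y$ to layer $m$. The \emph{defect} of the network is the sum of all these
products, plus the weight of the full paths whose word is not in $\cL$.
\end{definition}

Let $K\ge|\Sigma|$ bound the absolute values of the functions in the rules. Put
$R=(2q+1)(6K+1)$ and $c=8R(5q+21)$. Note that $c$ does not depend on $m$ or $\cL$.
This section proves the following.

\begin{proposition}[Simulation]\label{sim}
For every program and every $n\ge cm$ there are integer linear forms $\Psi$ and
$g_w$ $(w\in\Sigma^m)$, nonnegative on $\cC$ and computable in time elementary in
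$n$, with these properties.
\begin{enumerate}
\item[(a)] For each network of defect $0$ there is $f\in\cC$ with $\Psi(f)=0$
such that $g_w(f)$ is the weight of the full paths with word $w$, for all $w$.
\item[(b)] For each $f\in\cC$ there is a network of defect at most
$(2qm+1)\Psi(f)$ in which the full paths with word $w$ have weight $g_w(f)$, for
all $w$.
\end{enumerate}
\end{proposition}

\subsection{The interval system of a word}

We encode a word so that orbits travel along lanes and each letter shifts them
sideways. Lemma~\ref{orbit} will then compute the signs of the rules.

Call the integers $z\ge0$ \emph{slots}, and place slot $z$ at rank $8z$. Divide
the slots into consecutive \emph{tiers} of size $R$. Divide each tier, in the same
way, into $2q+1$ \emph{lanes}, whose slots have \emph{offsets} $-3K,\dots,3K$ in
order. There are two lanes $(r,0)$ and $(r,1)$ for each rule $r\in[1,q]$, and one
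register lane. Group the tiers into \emph{blocks} $1,\dots,m$, each with tiers
numbered $0,\dots,5q+19$. The bound on $n$ leaves room for one more tier.

Identify $\Sigma$ with a subset of $[1,K]$, and let $w\in\Sigma^m$. Each slot $z$
of a block is \emph{used} and has \emph{target} $z^*=z+R$, with the following
exceptions in block $j$.
\begin{itemize}
\item In the register lane of tier $5q+5$ only offset $0$ is used. Its target is
$z+R+w_j$.
\item In tier $5q+10$ only the offsets in $[-2K,2K]$ are used. The target is
$z+R+\alpha_r(w_j)$ in lane $(r,j\bmod2)$, and $z+R+\beta_r(w_j)$ in the other
lane of rule $r$.
\end{itemize}
Targets increase strictly with $z$. In each block, the slot of offset $0$ in lane
$(r,j\bmod 2)$ of tier $5r$ is \emph{special}. The system $\iv(w)$ has one member
for each used slot:
\[ (8z-3,\ 8z^*-7)\ \mbox{ if $z$ is special},\qquad
   (8z,\ 8z^*-7)\ \mbox{ otherwise}. \]
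Thus all ends are $1$ modulo $8$, the \emph{special starts} are $5$ modulo $8$,
and all other starts are even. The set of starts does not depend on $w$. The
member from the first exception is the \emph{register} of block $j$. Its end
determines $w_j$.

Suppose rule $r$ is imposed at $j$. Let $s$ be the special start in tier $5r$ of
block $j$. Let $e=8z-7$, where $z$ has offset $1$ in lane $(r,j\bmod2)$ of tier
$5q+15$ of block $j+1$. Call $(s,e)$ a \emph{critical window}; its length is even.
For a used slot $z$ we have $\phi(8z-7)=8z^*-7$. So the orbits of $s$ and $s+1$
follow targets from the offsets $0$ and $1$ of this lane. They are shifted first
by $\alpha_r(w_j)$ and then by $\beta_r(w_{j+1})$. Lemma~\ref{orbit} gives
\begin{equation}\label{sign}
\mu_{\iv(w)}(s,e)=\mbox{the sign of $w_jw_{j+1}$ under rule $r$}.
\end{equation}

Let $(s,\bar s)$ be the member from a special slot $\sigma$. The members from the
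slots $\sigma-R+1$ and $\sigma+R-1$ are the \emph{left} and \emph{right guards} of
$s$. The left guard has the form $(\underline s,s+4)$, and the right guard starts
at $\bar s-1$. The guards do not depend on $w$ and are pairwise disjoint. Every
member other than $(s,\bar s)$ is disjoint from at least one guard of $s$. An
interval system \emph{sees} a guard $(u,v)$ if it has $\phi(u)=v$.

\subsection{Patches and tests}

Other windows of even length will be balanced by adding paths of two kinds. Let
$s$ be a special start, and let $\bar s\le t\le n+1$ with $t\equiv1\pmod8$. To
\emph{patch} $(s,t)$, delete all members that meet it and insert one of the pairs
\[ (s-1,s+2),\ (s,t)\quad\mbox{(positive patch)},\qquad
   (s,s+7),\ (s+5,t)\quad\mbox{(negative patch)}. \]
A system is \emph{allowed} if it arises from some $\iv(w)$, $w\in\Sigma^m$, by
patching disjoint windows, with no positive patch on a critical window. In an
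allowed system:
\begin{itemize}
\item if there is a patch at $s$, then neither guard of $s$ is seen;
\item if there is no patch at $s$ or at an earlier special start, then
$(s,\bar s)$ and both guards of $s$ are members.
\end{itemize}

A \emph{test} on a window is a property of interval systems whose indicator is a
linear combination of the constant $1$ and the indicators that subwindows are
free. The following are tests on $(u,v)$, as are their negations: that a
subwindow is free; that $\phi(u)=v'$, for a given $v'\le v$; and that
$\phi(u)\le v<\phi(u+1)$. We call the last one the \emph{start test}. It holds if
$(u,v)$ is a member, and it implies that $u$ is a start.

The indicator that several disjoint windows are all free is a coordinate of
$\chi_\iv$: take for $S$ the ranks that they do not cross. Hence a conjunction of
tests on disjoint windows is an integer linear form in $\chi_\iv$.

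Let $g_w$ be the form saying that all left guards are seen and that $\phi$ agrees
with $\phi_{\iv(w)}$ at the start of every register. Let $\Psi_0$ be the sum of
all conjunctions of tests on disjoint windows that fail for every allowed system.
Put
\[ \Psi=\Psi_0+\sum_{w\notin\cL}g_w. \]
If $\Psi_0(\chi_\iv)=0$, then \emph{any tests on disjoint windows that hold for
$\iv$ hold simultaneously for some allowed system}. We call this argument
\emph{comparison}.

\begin{lemma}[Rigidity]\label{rigid}
Suppose $\Psi_0(\chi_\iv)=0$.
\begin{enumerate}
\item[(i)] If $\iv$ sees all left guards, then $\iv=\iv(w)$ for some $w$.
\item[(ii)] Let $(s_0,e)$ be critical. If the first special start whose left guard
is not seen lies in $[s_0,e)$, then $\mu_\iv(s_0,e)\le0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the start test, each start of $\iv$ is a start of the systems $\iv(w)$, or is
$s-1$ or $s+5$ for a special start $s$.

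(i) An allowed system that sees one guard of each special start has no patches.
Comparison using the left guards therefore shows that $\iv$ sees all right guards,
and that its registers spell a word $w$.

Let $(u,v)$ be a member of $\iv(w)$ that is neither special nor a register. For
each special start choose a guard disjoint from $(u,v)$. If $(u,v)$ comes from
tier $5q+10$, test the register of its block as well. Every allowed system passing
these tests has $\phi(u)=v$, and hence so does $\iv$.

Now let $s$ be special, with slot $\sigma$. The right guard of $s$ and the other
left guards show that $(s-1,\bar s-1)$ is free in $\iv$. The window from slot
$\sigma+R$ starts at $\bar s+7$ and is not free in $\iv$. If it is not free in an
allowed system that sees the earlier left guards, then any patch at $s$ ends at
$\bar s$. With or without such a patch, $(s,\bar s)$ is not free. Thus
$\phi_\iv(s-1)=\phi_\iv(s)=\bar s$, and $s-1$ is not a start. Nor is $s+5$, by the
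start test together with the left guard of $s$. So $\iv$ has no extra starts, and
$\phi_\iv$ agrees with $\phi_{\iv(w)}$ at all starts of $\iv(w)$. Hence
$\iv=\iv(w)$.

(ii) Let $s$ be that first special start. We add the earlier left guards to every
comparison; they are disjoint from all windows used below. So the allowed systems
we compare with have no patch at an earlier special start. In such a system
$\phi(\underline s)$ is $s+2$, $s+4$ or $s+7$, according as there is a positive
patch, no patch or a negative patch at $s$. Call $\iv$ \emph{positive} if
$\phi_\iv(\underline s)<s+4$ and \emph{negative} if $\phi_\iv(\underline s)>s+4$.
This \emph{sign test} is a test on the left guard, and forces a patch of that sign
at $s$. Let $u_0$ be the first start of $\iv$ after $s+5$, or $\infty$ if there
is none.

\emph{Case 1: $u_0<e$.} An allowed system with a patch $(s,t)$ and a start at
$u_0$ has $t\le u_0$. So the sign test and the start test at $u_0$ give
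$u_0\ge\bar s$. If $\iv$ is negative, they also show that $(s+5,u_0)$ is not free.
Suppose $\iv$ is positive. Every comparison system with a start at $u_0$ has
$(s,u_0)$ nonfree, whether or not it has a patch at $s$. So the same holds for
$\iv$. Moreover, the sign test excludes a start at $s+5$. For either sign, then,
no member of $\iv$ crosses $u_0$. By Lemma~\ref{orbit}, $\mu_\iv(s_0,e)=0$.

\emph{Case 2: $u_0\ge e$ and $s=s_0$.} In a comparison system $\phi(s)$ is
$\bar s$, or $s+7$, or the end of a positive patch at $s$. None of these equals
$e$. Hence $\phi_\iv(s)\ge s+7$ and $\phi_\iv(s)\ne e$. Since $u_0\ge e$, all later
elements of the orbit of $s$ exceed $e$. Thus $e\notin\mathrm{Orb}(s)$, and
$\mu_\iv(s_0,e)\le0$.

\emph{Case 3: $u_0\ge e$ and $s>s_0$.} It suffices to show that no member $(u,v)$
of $\iv$ crosses $s-1$. Suppose one does. The windows $(\underline s-8,s-4)$ and
$(s-1,\bar s)$ are nonfree in every comparison system, hence in $\iv$. As $(u,v)$
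is a minimal nonfree window, $u>\underline s-8$ and $v<\bar s$. So $(u,v)$ is
disjoint from the right guard of $s$. That guard lies in $(s+6,e)$ and is
therefore free in $\iv$. A comparison system in which it is free has a patch at
$s$, and so has no start strictly between $\underline s-8$ and $s-1$. This
contradicts the start test on $(u,v)$.
\end{proof}

\subsection{Proof of Proposition~\ref{sim}}

(a) Delete everything that is not on a full path. Then all excesses are zero.
Replace each vertex of layer $j$ by a path of weight $1$, its \emph{trunk},
running from the beginning of tier $5q+13$ of block $j$ to the beginning of tier
$5q+4$ of block $j+1$. The trunks for layers $0$ and $m$ extend to ranks $0$ and
$n+1$. Replace each edge by a path of the same weight joining the two trunks.

On a full path with word $w$, mark the subpaths lying over the members of
$\iv(w)$. A path is free if it contains no marked path. The members that depend on
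$w_j$ lie over the path replacing the $j$th edge. So the markings are consistent,
and a full path with word $w$ has system $\iv(w)$.

Suppose $x,y$ lie at ranks $s,t$ with $t-s$ positive and even, and that
$\nu=\sum_{p:x\to y}\wt(p)\mu(p)$ is not zero. By Lemma~\ref{orbit}, for some such
$p$ both $s+1$ and $t-1$ are crossed by members inside $(s,t)$. So $s$ is a start
and $t$ is an end. By parity $s$ is special, and $t\ge\bar s$. Add a new path of
weight $|\nu|$ from $x$ to $y$. Mark it according to the patch on $(s,t)$ whose
sign is opposite to that of $\nu$. The mark over $(s-1,s+2)$ uses the unique edge
into $x$. Do this for all such pairs at once.

On a critical window $\nu\ge0$ by (\ref{sign}), so only negative patches occur
there. Every full path is obtained from an old one by substituting new paths, so
its system is allowed. If it uses the new path over $(s,t)$, then the ranks $s-1$
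and $t$ are not crossed. By Lemma~\ref{orbit}, the only window of even length that
meets $(s,t)$ and has $\mu\ne0$ is then $(s,t)$ itself, where $\mu$ is the sign of
the patch. So the new diagram is balanced. Patched paths contribute nothing to any
$g_w$, and (a) follows from Proposition~\ref{cone}.

(b) Write $f=f(Q)$ with $Q$ balanced. Extend the last block to rank $n+1$. The
vertices of the network are those of $Q$ at the boundaries of the blocks. Its
edges are the paths across one block that see all left guards of the block and
whose register spells a letter; that letter is the label. Then full paths with
word $w$ have weight $g_w(f)$. Call a full path $p$ of $Q$ \emph{faulty} if
$\Psi_0(\chi_{\iv_p})\ne0$. The faulty paths have total weight at most $\Psi(f)$.

Consider a rule imposed at $j$, with critical window $(s,e)$, and vertices $x,y$
in layers $j-1,j+1$ of the network. Fix network paths $p'$ from layer $0$ to $x$
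and $p''$ from $y$ to layer $m$. Let $p$ range over the paths of $Q$ from $x$ to
$y$ that see the left guards of those special starts of block $j$ that precede
$s$. This condition involves only the part of $p$ before $s$. So balance gives
\[ \sum_p\wt(p)\,\mu(p|_{(s,e)})=0. \]
If $p'pp''$ is not faulty, then by Lemma~\ref{rigid} and (\ref{sign}) there are
two possibilities. Either $p$ is a network path and $\mu(p|_{(s,e)})$ is its sign,
or $p$ is not a network path and $\mu(p|_{(s,e)})\le0$. Always $|\mu|\le1$.
Hence the excess at $x,y$ is at most twice the weight of those $p$ for which
$p'pp''$ is faulty. Multiply by $\wt(p')\wt(p'')$ and sum over $x,y,p',p''$. This
rule and position contribute at most $2\Psi(f)$ to the defect. The words outside
$\cL$ contribute at most $\Psi(f)$. \qed

\section{Nested counters}\label{s-count}

\subsection{The program}

A \emph{tile set} is a finite set with two relations, ``may stand left of'' and
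``may stand below'', and two subsets, of \emph{first} and \emph{last} tiles. A
\emph{row} of width $T$ is a sequence $r_0,\dots,r_{T-1}$ that begins with a first
tile and ends with a last tile, in which each tile may stand left of the next. A
row $r'$ \emph{follows} $r$ if each $r_p$ may stand below $r'_p$. A \emph{cycle} is
a cyclic sequence of distinct rows, each following the one before. It may have
length one.

The \emph{counter tiles} are the triples $(b,c,z)\in\{0,1\}^3$, consisting of a
bit, a carry and a flag. Such a tile is first if $c=1$, and last if $z=bc$. It may
stand left of $(b',c',z')$ if $c'=bc$ and $z'=z$, and below it if
$b'\equiv b+c\pmod 2$. The rows of width $T$ correspond to the binary expansions of
the numbers $0,\dots,2^T-1$. To follow is to add $1$ modulo $2^T$. The flag is $1$
only for the number $2^T-1$.

Fix $k\ge2$ and a second tile set $\Gamma$ that has a row of width $T_k$. Give its
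tiles the flag $0$. The \emph{standard graph} $\cG$ has vertex sets
$V_0,\dots,V_{k+1}$, its \emph{levels}. Here $V_0=\{0\}$. For $h<k$, $V_{h+1}$ is
the set of counter rows of width $T_h$, identified with $\{0,\dots,T_{h+1}-1\}$.
The top level $V_{k+1}$ is the set of $\Gamma$-rows of width $T_k$. The labelled
edges are:
\begin{itemize}
\item $\sJ$, from every vertex to every vertex;
\item a loop $\sE$ at every vertex, and loops $\sB$ and $\sS_1$ at the vertex of
$V_0$;
\item $\sS_z$, from each row with flag $z$ to each row that follows it;
\item $\sU_\tau$ from $p\in V_h$ to $r\in V_{h+1}$, and $\sD_\tau$ from $r$ to $p$,
where $\tau=r_p$.
\end{itemize}
These labels form $\Sigma$, which does not depend on $k$. A word is
\emph{forbidden} if it labels no walk in $\cG$. For $m\ge6k+14$, let $\cL$ consist
of the words of length $m$ that begin and end with $\sJ$ and are not forbidden.

We write sets of letters as sums: $\sS=\sS_0+\sS_1$, $\sU=\sum\sU_\tau$ and
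$\sD=\sum\sD_\tau$. Let $\sU_{[b]}$ and $\sD_{[b]}$ be the sums over the counter
tiles with bit $b$. A rule is written with its negative words on the left and its
positive words on the right. An equation stands for two rules.
\begin{align}
&\sJ A=\sJ\sJ\ \mbox{ for }A=\sE,\ \sS,\ \sU+\sB; \qquad \sJ\sD\le\sJ\sJ;\tag{R1}\\
&A\sJ=\sJ\sJ\ \mbox{ for }A=\sE,\ \sS,\ \sD+\sB; \qquad \sU\sJ\le\sJ\sJ;\tag{R2}\\
&\sS\sU=\sE\sU,\qquad \sD\sS=\sD\sE,\qquad \sU\sS=\sU\sE;\tag{R3}\\
&\sU_\tau\sE\le\sE\sU_\tau,\qquad
 \sU_\tau\sS\le\sum_{\tau':\ \tau\ \mathrm{below}\ \tau'}\sE\sU_{\tau'};\tag{R4}\\
&\sS_0\sU_\tau\le\sum_{\tau'\ \mathrm{left\ of}\ \tau}\sU_{\tau'}\sE,\qquad
 \sS_1\sU\le\sum_{\tau'\ \mathrm{last}}\sU_{\tau'}\sE;\tag{R5}\\
&\sum_{\tau'\ne\tau}\sU_\tau\sD_{\tau'}\le\sD_{[0]}\sU_{[1]}+\sD_{[1]}\sU_{[0]}.\tag{R6}
\end{align}
Here $\tau$ ranges over all tiles. The rules are imposed everywhere, except (R1) at
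position $m-1$ and (R2) at position $1$.

These are rules in the sense of Section~\ref{s-net}. Those in (R1)--(R3) have the
form $AA'\le AA''$ with $A',A''$ disjoint, or its mirror image. Take $\alpha=0$ on
$A$, $\beta=0$ on $A'$ and $\beta=1$ on $A''$. The others have at most three terms
$A_iA'_i$, with the $A_i$ disjoint and the $A'_i$ disjoint. Take $\alpha=3i$ on
$A_i$, and $\beta=-3i$ or $1-3i$ on $A'_i$ according to the side. Set all
remaining values equal to $20$.

\begin{lemma}\label{model}
For each cycle in $V_{k+1}$ there is a network of defect $0$ of the following form.
Restrict the top level of $\cG$ to the rows of the cycle, and its $\sS$-edges to
those of the cycle. Each layer is a copy of the remaining vertices. Consecutive
layers are joined by all remaining edges, except that the first and last steps use
only $\sJ$. The weight of an edge depends only on its type
$(\sJ,\sE,\sB,\sS,\sU$ or $\sD)$ and the levels of its ends.
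\end{lemma}
\begin{proof}
Let $N_h$ be the number of remaining vertices of level $h$. Put $\eta_{-1}=1$, and
choose $\eta_h>0$ with $\eta_h^2N_hN_{h+1}\le\eta_{h-1}^2$. Give weight $\eta_h$ to
the $\sU$- and $\sD$-edges between levels $h$ and $h+1$, and weight $1$ to the
$\sE$-, $\sB$- and $\sS$-edges. Let $\xi$ be the column vector with entry $\xi_h$
on level $h$, where $\xi_0=1$ and $\xi_{h+1}=\eta_hN_h\xi_h$. Give $\sJ$ the weight
matrix $\xi\xi^{\top}/\xi^{\top}\xi$.

The rules are now entrywise matrix inequalities. We have $\sJ^2=\sJ$, and $\sS$
permutes each level. Also $\xi^\top(\sU+\sB)=\xi^\top$ and
$\xi^\top\sD\le\xi^\top$. With $\sD=\sU^\top$ this gives (R1)--(R3). Rules (R4) and
(R5) restate the definitions of rows and of following. The left side of (R6) is
nonzero only between distinct vertices of one level $h$, with $1\le h\le k$, and
there it is at most $\eta_h^2N_{h+1}$. The two vertices differ in some bit, so the
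right side is at least $\eta_{h-1}^2$.
\end{proof}

\subsection{Networks of small defect}

Now fix any network, and let $\delta$ be its defect. We show that it maps to $\cG$
with few errors. \emph{From here on, implied constants are bounded by a fixed
polynomial in $m+|\Gamma|$.}

Let $\lambda(x)$ and $\varrho(x)$ be the weights of the paths using only $\sJ$ from
layer $0$ to $x$, and from $x$ to layer $m$. The \emph{mass} of a set $\Pi$ of paths
between two fixed layers is
\[ |\Pi|=\sum_{(p:x\to y)\in\Pi}\lambda(x)\wt(p)\varrho(y). \]
Vertices count as paths of length zero. Write $A\Pi$ and $\Pi A$ for the sets of
extensions of members of $\Pi$ by one edge labelled in $A$. For paths within the
layers $[2,m-2]$, the definition of the defect gives the following.
\begin{enumerate}
\item[(M1)] For $A=\sJ,\sE,\sS,\sU+\sB$, the masses of $A\Pi$ and $\Pi$ differ by at
most $\delta$. Also $|\sD\Pi|\le|\Pi|+\delta$. The same holds for $\Pi A$, with
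$\sU$ and $\sD$ exchanged.
\item[(M2)] Given a rule and a set of pairs of endpoints, the mass of the left-side
paths joining these pairs exceeds that of the right-side paths by at most $\delta$.
\item[(M3)] Paths with forbidden words have mass at most $\delta$.
\end{enumerate}
By (M1), among the paths with a given sequence of edge types, those containing a
member of $\Pi$ have mass at most $|\Pi|+O(\delta)$.

A set of paths into $x$ has \emph{share} at least $\gamma$ if the sum of
$\lambda(x')\wt(p)$ over its members $p:x'\to x$ is at least $\gamma\lambda(x)$.
Attaching such a set to a path from $x$ gives at least $\gamma$ times the mass of
that path. Shares of paths out of $x$ are defined with $\varrho$.

Let $Z_h$ be the range of layers $[k+4+2h,\ m-k-4-2h]$. Give a vertex $x$ in $Z_0$
the \emph{level} $h\in[0,k+1]$ if the $\sB\sU^h$-paths into $x$ and the
$\sD^h\sB$-paths out of $x$ both have share at least $1/(2k+4)$. If several $h$
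qualify, choose one. A path of length at most two in $Z_0$ is \emph{misplaced} if
one of its ends has no level, or if no walk of $\cG$ between those two levels has
its word.

\begin{lemma}\label{levels}
Misplaced paths have mass $O(\delta)$.
\end{lemma}
\begin{proof}
Let $\cX$ be the set of vertices in a layer for which the condition on incoming
paths fails for every $h$. The word $\sU^{k+2}$ is forbidden, so (M1) and (M3) give
\[ |\cX|\le\sum_{h=0}^{k+1}|\sB\sU^h\cX|+O(\delta)\le|\cX|/2+O(\delta). \]
Thus $|\cX|=O(\delta)$, and likewise for outgoing paths. Any other vertex without a
level satisfies the two conditions for some $h\ne h'$. Attaching the corresponding
paths gives the forbidden word $\sB\sU^h\sD^{h'}\sB$ and loses a factor of at most
$(2k+4)^2$ in mass. In the same way, a misplaced path with word $w$ between levels
$h$ and $h'$ extends to the forbidden word $\sB\sU^hw\sD^{h'}\sB$. Apply (M3).
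\end{proof}

Suppose vertices have been given values $\theta(x)$ in $\cG$. An edge $x\to y$ is
\emph{wrong} if $\cG$ has no edge $\theta(x)\to\theta(y)$ with its label. A
\emph{clash} at level $h$ is a path labelled $\sU_\tau\sD_{\tau'}$, with
$\tau\ne\tau'$, whose ends have level $h$ and the same value.

\begin{lemma}[Counter Lemma]\label{counter}
There is a number $C$, polynomial in $m+|\Gamma|$, and there are values
$\theta(x)\in V_h$ for the vertices of level $h$ in $Z_h$, such that the following
holds for $0\le h\le k+1$. Within $Z_h$, the wrong edges with both ends of level at
most $h$, and the clashes at level $h$, have mass at most
\[ \eps_h=C^{h+1}(T_0T_1\cdots T_{h-1})^3\,\delta. \]
\end{lemma}
\begin{proof}
At level $0$ there is only one value, and wrong edges and clashes are misplaced.
Suppose the claim holds up to $h\le k$, and put $T=T_h$ and $\eps=\eps_h$. Call the
value of a vertex of level $h$ its \emph{position}. Call a path \emph{negligible}
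if it contains a misplaced edge, or a wrong edge between levels at most $h$. The
negligible paths below have length at most two and lie in $Z_h$, so they have mass
$O(\eps)$. The letters $X,Y$ denote vertices of level $h+1$ in $Z_{h+1}$.

\emph{Step 1: all positions occur.} Let $\cX$ be a set of such vertices in one
layer, and choose a position $p(X)$ for each. Let $\Pi_j$ consist of the
$\sD$-edges from each $X\in\cX$ to position $p(X)+j$ modulo $T$. Apart from
negligible ones, the paths in $\Pi_j\sS$ end at position $p(X)+j+1$. Apart from
negligible ones, the $\sD\sE$-paths with such ends lie in $\Pi_{j+1}\sE$. So (M1),
(M2) and the rule $\sD\sS=\sD\sE$ give $|\Pi_j|\le|\Pi_{j+1}|+O(\eps)$. Also
$|\cX|\le\sum_j|\Pi_j|+O(\eps)$ by (M1). Hence
\begin{equation}\label{spread}
|\cX|\le T\,|\Pi_0|+O(T^2\eps).
\end{equation}
The rule $\sS\sU=\sE\sU$ gives the same bound for incoming $\sU$-edges.

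\emph{Step 2: each position carries one tile.} Put $\gamma=1/(2T(|\Gamma|+8))$.
Call $X$ \emph{regular} if for every position $p$ there is a tile $\tau=r_p(X)$ such
that the $\sU_\tau$-edges from position $p$ into $X$, and the $\sD_\tau$-edges from
$X$ to position $p$, both have share at least $\gamma$.

Apply (\ref{spread}) to the vertices at which some position has share less than
$1/(2T)$ on a given side. They have mass $O(T^2\eps)$. At every other $X$, each
position has a tile of share at least $\gamma$ on each side. If the two tiles
differ for some position, then $X$ is the middle vertex of clashes of mass at least
$\gamma^2|X|$. So the irregular vertices have mass $O(T^2\eps)$.

Call a $\sU_\tau$-edge from position $p$ into $X$, or a $\sD_\tau$-edge from $X$ to
position $p$, \emph{false} if $X$ is irregular or $\tau\ne r_p(X)$. A false edge at
a regular vertex extends to clashes with share at least $\gamma$. So the false
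edges have mass $O(T^2\eps)$.

\emph{Step 3: the tiles fit.} Consider the regular vertices $X$, and the edges
$X\to Y$ between regular vertices, that have one of the faults listed below at some
position $p$. Choose one such $p$ for each, put $\tau=r_p(X)$, and attach the
$\sU_\tau$-edges from position $p$ into $X$. This loses a factor of at most
$1/\gamma$ in mass. In each case the resulting paths have mass $O(T^2\eps)$, by
(M1)--(M3) and the reason given.
\begin{itemize}
\item The tile $\tau$ belongs to the wrong tile set for level $h+1$. Then the
attached edges are misplaced.
\item The edge is $\sE$ and $r_p(Y)\ne\tau$, or it is $\sS$ and $\tau$ may not stand
below $r_p(Y)$. Rule (R4) leads to $\sE\sU$-paths that are negligible or end in a
false edge.
\item The edge is $\sS_z$ and $z$ is not the flag of $\tau$. Then $\sU_\tau\sS_z$ is
forbidden.
\item We have $p>0$ and $r_{p-1}(X)$ may not stand left of $\tau$, or $p=0$ and
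$r_{T-1}(X)$ is not last. Prepend an $\sS$-edge. Unless the path is negligible, this
is $\sS_0$ from position $p-1$, or $\sS_1$ from position $T-1$, respectively. Rule
(R5) and then (R4) lead to $\sE\sU$-paths that are negligible or end in a false edge.
\item We have $p=0$ and $\tau$ is not first. Prepend an $\sS$-edge. The path is
negligible or has the forbidden word $\sS_1\sU_\tau$.
\end{itemize}
So the vertices and edges with faults have mass $O(T^3\eps)$. If $X$ is regular and
$(r_p(X))_p\in V_{h+1}$, let this row be $\theta(X)$. Otherwise choose $\theta(X)$
arbitrarily. Every new wrong edge is misplaced, is false, has a fault, or meets a
vertex of the latter kind. So the wrong edges have mass $O(T^3\eps)$.

Finally, (R6) bounds the clashes at level $h+1$ by paths $\sD_{[b]}\sU_{[1-b]}$ whose
ends have the same value. No closed walk in $\cG$ has such a word, so each of these
paths contains a wrong or misplaced edge. This completes the induction.
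\end{proof}

\section{Extreme rays, facets and valid inequalities}\label{s-main}

\begin{theorem}\label{main1}
There is a constant $\kappa>0$ such that, for all $n\ge1$, the number of extreme
rays and the number of facets of $\CE$ both lie between
$T_{\lfloor\kappa n\rfloor}$ and $T_{n+5}$.
\end{theorem}
\begin{proof}
A face of a pointed polyhedral cone is determined by the extreme rays it contains,
and also by the facets containing it. So each of the two numbers is at most $2$ to
the power of the other. The upper bounds now follow from Proposition~\ref{cone}.
For the lower bounds it suffices to find $T_k$ extreme rays whenever
$n\ge c(6k+14)$, with $c$ an absolute constant.

Let $\Gamma=\{0,1\}$, with all adjacencies permitted and with both tiles first and
last. Every binary string of length $T=T_k$ is then a row, and is a cycle by itself.
Take $m=6k+14$. The alphabet and the rules do not depend on $k$, so neither does the
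constant $c$ of Proposition~\ref{sim}. For $\tau,\tau'\in\Gamma$, let
$g_{\tau\tau'}$ be the form $g_w$ for the word
$w=\sJ^{3k+6}\sU_\tau\sD_{\tau'}\sJ^{3k+6}$. We claim that the linear map
\[ (g_{00}+g_{01}+g_{10}+g_{11},\ \ g_{10}+g_{11},\ \ g_{11}) \]
sends the face $\cC\cap\{\Psi=0\}$ onto the cone generated by
\begin{equation}\label{parabola}
(1,t,t^2),\qquad t=0,\ \frac1T,\ \frac2T,\ \dots,\ 1.
\end{equation}

Take a row with a proportion $t$ of ones. Lemma~\ref{model} and
Proposition~\ref{sim}(a) give a point of the face whose image is a positive multiple
of $(1,t,t^2)$.

Conversely, a point of the face gives a network with $\delta=0$, in which
$g_{\tau\tau'}$ is the mass of the $\sU_\tau\sD_{\tau'}$-paths centred on the middle
layer. Paths through a wrong edge, a misplaced edge or a vertex of mass zero
contribute nothing. So consider a middle vertex $X$ of level $k+1$ with $|X|>0$. By
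(\ref{spread}), its $\sD$-edges to each position have mass at least $|X|/T$. By (M1)
they have total mass at most $|X|$, so equality holds. The same is true of its
incoming $\sU$-edges. If $\theta(X)$ has a proportion $t$ of ones, then $X$ therefore
contributes $|X|(1,t,t^2)$. This proves the claim.

The $T+1$ vectors (\ref{parabola}) lie on a parabola, so all of them are extreme.
Hence the face, and with it $\cC$, has at least $T_k+1$ extreme rays.
\end{proof}

Auxiliary variables do not help: a polyhedral cone that maps linearly onto $\CE$ has
at least as many faces, so it too has tower-many facets. The theorem also shows that
Conjecture~3.3 of \cite{BH1} fails in all large ranks.

The class {\sc Tower} consists of the problems decidable in time $T_{e(\ell)}$ on
inputs of length $\ell$, for some elementary function $e$. Completeness refers to
elementary many-one reductions, and a complete problem has no algorithm with
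elementary running time \cite{Sch}.

\begin{theorem}\label{main2}
The following problem is {\sc Tower}-complete. Given $n$ and integers $a_S$
$(S\subseteq[1,n])$, decide whether $\sum_Sa_Sf_S(P)\ge0$ for all Eulerian posets $P$
of rank $n+1$.
\end{theorem}
\begin{proof}
Membership follows from Proposition~\ref{cone}. The class is closed under
complement. By its definition, the following problem is hard for it: given a
deterministic Turing machine and $k\ge2$ in unary, does the machine halt when started
at the left end of a blank tape of $T_k$ cells, without leaving the tape? We may
assume that it enters its final state only with a blank tape and the head at the
left end.

Encode the machine by tiles in the usual way. A tile is a triple of consecutive
cells, with end markers, and the only row that follows a configuration is the next
configuration, if there is one. Add a tile $\tau_0$ that is first and last, and may
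stand beside itself only. Allow it below the tiles of the initial configuration and
above those of the final one. Call this tile set $\Gamma$. The only row containing
$\tau_0$ is the constant row $r^0$, and $r^0$ lies on a cycle if and only if the
machine halts.

The bound in Lemma~\ref{counter} has a coefficient of tower size, which an elementary
reduction cannot write down. We cancel it by requiring rare events at every level.
Put $t_j=\sB\sU^j\sS_1\sJ$, and let $G$ be the sum of the forms $g_w$ over the words of
\[ \sJ^{3k+6}\ \sU_{\tau_0}\sJ\ t_k^3\,t_{k-1}^3\cdots t_1^3\ \sJ^{3k+6}. \]
Take $m$ to be the length of these words, and $n=cm$. If $r^0$ lies on a cycle, then
Lemma~\ref{model} and Proposition~\ref{sim}(a) give a point of $\cC$ with $\Psi=0$ and
$G>0$.

Suppose $r^0$ lies on no cycle. Take any point of $\cC$ and the network given by
Proposition~\ref{sim}(b). Let $A$ be the set of rows reachable from $r^0$ in one or
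more steps, so that $r^0\notin A$. Write $\cX_i(A)$ for the vertices of layer $i$ with
value in $A$. Apply (M1) and Lemma~\ref{counter}, going forward along $\sS$ and then
backward along $\sE$. For $i,i+1$ in $Z_{k+1}$ we get
\[ |\cX_i(A\cup\{r^0\})|\le|\cX_{i+1}(A)|+O(\eps_{k+1})\le|\cX_i(A)|+O(\eps_{k+1}). \]
So the vertices with value $r^0$ have mass $O(\eps_{k+1})$, and hence so do the
$\sU_{\tau_0}$-edges into layer $i$.

Let $G_i$ be the weight of the full paths whose words are obtained from those of $G$ by
keeping the first $i$ occurrences of $\sS_1$ and relaxing the others to $\sS$. Then
$G_{3k}=G$, and we have just shown that $G_0=O(\eps_{k+1})$. If occurrence $i+1$ belongs
to a factor $t_j$, we claim that
\begin{equation}\label{damp}
G_{i+1}\le G_i/T_j+O(\eps_j).
\end{equation}
Among the paths counted by $G_i$, let $a(p)$ and $b(p)$ be the weights of those in which
this $\sS$-edge starts, respectively ends, at a vertex with value $p\in V_j$. Define
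$a'(p)$ and $b'(p)$ in the same way, with this $\sS$ replaced by $\sE$. The edge is
followed by $\sJ$ and preceded by $\sU$, so (R2) and (R3) give
\[ \sum_p|a(p)-a'(p)|+\sum_p|b(p)-b'(p)|=O(\delta). \]
By Lemmas~\ref{levels} and~\ref{counter}, with $p$ taken modulo $T_j$,
\[ \sum_p|a'(p)-b'(p)|+\sum_p|a(p)-b(p+1)|=O(\eps_j). \]
Hence $\sum_p|a(p+1)-a(p)|=O(\eps_j)$, and every $a(p)$ is at most $G_i/T_j+O(\eps_j)$.
In a path counted by $G_{i+1}$ the edge starts at the value $T_j-1$, unless this factor
$t_j$ contains a misplaced edge or a wrong edge between levels at most $j$. This proves
(\ref{damp}).

Apply (\ref{damp}) three times for each of $j=k,\dots,1$. Since $T_0=1$,
\[ G\le\sum_{j=1}^{k+1}\frac{O(\eps_j)}{(T_0\cdots T_{j-1})^3}=O(C^{k+2}\delta). \]
Also $\delta\le(2qm+1)\Psi$. So $G\le M\Psi$ on all of $\cC$, where
$M=(m+|\Gamma|)^{c'k}$ for an absolute integer constant $c'$.

Thus $M\Psi-G\ge0$ holds on $\cC$ if and only if the machine does not halt. This form is
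computable in elementary time. Multiplying its $S$-coefficient by $2^{n-|S|}$ gives the
required integers $a_S$.
\end{proof}

We have not determined the best constant $\kappa$. The value given by our construction
is very small, so the theorems say nothing new about particular small ranks. It would
be interesting to know whether the height of the tower, divided by $n$, has a limit.
The posets of Lemma~\ref{realize} need not be lattices, and the same questions for
Eulerian lattices are not settled here.

\end{document}
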